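# The conifold gap and the holomorphic anomaly equations for all thirteen hypergeometric Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conifold gap conjecture of Huang, Klemm and Quackenbush, in every genus, for all thirteen smooth one-parameter Calabi–Yau complete intersections in weighted projective spaces. We also prove Yamaguchi–Yau finite generation and the holomorphic anomaly equations for them. These statements were previously known for the four hypersurfaces.

## 1. Results

Let $X\subset\mathbb P(w_1,\dots,w_{r+4})$ be a general complete intersection of degrees $d_1,\dots,d_r$ from the list

$$X_5(1^5),\quad X_6(1^42),\quad X_8(1^44),\quad X_{10}(1^32\,5),$$
$$X_{3,3}(1^6),\quad X_{4,2}(1^6),\quad X_{3,2,2}(1^7),\quad X_{2,2,2,2}(1^8),$$
$$X_{4,3}(1^52),\quad X_{4,4}(1^42^2),\quad X_{6,2}(1^53),\quad X_{6,4}(1^32^23),\quad X_{6,6}(1^22^23^2).$$

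Each is a smooth Calabi–Yau threefold that misses the orbifold locus. Put
$$\kappa=\frac{\prod d_i}{\prod w_j},\qquad \mu=\frac{\prod d_i^{d_i}}{\prod w_j^{w_j}},\qquad \theta=q\frac d{dq},\qquad \delta=1-\mu q,$$
$$c_d(H,z)=\frac{\prod_i\prod_{m=1}^{d_id}(d_iH+mz)}{\prod_j\prod_{m=1}^{w_jd}(w_jH+mz)},\qquad I=\sum_{d\ge0}q^dc_d=I_0+I_1\frac Hz+\cdots .$$
Let $t=\log q+I_1/I_0$. Then $I_0$ and $I_0t$ are killed by a hypergeometric Picard–Fuchs operator
$$\theta^4-\mu q\prod_{k=1}^4(\theta+\nu_k).\tag{1}$$

Let $F_g(t)$ be the genus $g$ Gromov–Witten potential of $X$, including the classical terms for $g\le1$. Define
$$\mathcal F_{g,m}=I_0^{2-2g}(\theta t)^m\,\partial_t^mF_g,\qquad \mathcal F_g=\mathcal F_{g,0},\qquad A=\theta\log\theta t,\qquad B=\theta\log I_0,$$
$$\mathcal R=\mathbb C[q,\delta^{-1}][A,B,\theta B,\theta^2B],\qquad \mathcal Q=(\theta-A-B)(\theta-B)=\theta^2-U_1\theta+U_2 .$$

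We use three standard facts.

* The ring $\mathcal R$ is closed under $\theta$, it is also generated over $\mathbb C[q,\delta^{-1}]$ by $B,U_1,U_2,\theta U_2$, and $\mathcal F_{0,3}=\kappa/\delta$ [YY, HKQ].
* The differential Galois group of (1) is $Sp_4(\mathbb C)$ [BH], and $I_0,I_0t$ span a Lagrangian plane. The stabiliser of $A$ and $B$ is a Borel subgroup, so the four generators of $\mathcal R$ are algebraically independent over $\mathbb C(q)$.
* At the conifold point $\delta=0$ the exponents are $0,1,1,2$, and the monodromy is a transvection.

Put $l=\log(\mu q)$. Let $\varpi_1=l+O(l^2)$ be the vanishing period, so that $\varpi_1\log l+(\text{holomorphic})$ solves (1). Let $\varpi_0=1+O(l)$ be any holomorphic solution. These two also span a Lagrangian plane, so a Galois automorphism $\sigma$ sends $(I_0,I_0t)$ to $(\varpi_0,\varpi_1)$. On $\mathcal R$, the map $\sigma$ is the usual substitution of conifold periods into the generators.

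**Theorem A.** For all thirteen threefolds and all $g\ge2$,
$$\mathcal F_g\in\mathbb C[q,\delta^{-1}][U_1,U_2,\theta U_2]\subset\mathcal R .$$
With $B,\theta B,\theta^2B$ held fixed,
$$\frac{\partial\mathcal F_g}{\partial A}=-\frac{\delta}{2\kappa}\Big(\mathcal F_{g-1,2}+\sum_{h=1}^{g-1}\mathcal F_{h,1}\mathcal F_{g-h,1}\Big).$$

**Theorem B (conifold gap).** Let $t_c=\sqrt\kappa\,\varpi_1/\varpi_0$. For all thirteen threefolds and all $g\ge2$,
$$\varpi_0^{2g-2}\,\sigma(\mathcal F_g)=\frac{(-1)^{g-1}B_{2g}}{2g(2g-2)}\,t_c^{2-2g}+(\text{holomorphic at }t_c=0),$$
where $B_{2g}$ is the Bernoulli number.

### Previous work

Theorem A was predicted in [BCOV, YY]. Theorem B was conjectured for these thirteen families in [HKQ], following [GV].

* Finite generation and the anomaly equations were proved for the quintic by Chang–Guo–Li [CGL], using mixed-spin-P fields; see also Guo–Janda–Ruan [GJR]. Lei [Le] treated $X_6,X_8,X_{10}$.
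* The gap was proved for local $\mathbb P^2$ by Brini [Br], and for toric mirror curves by Chen–Chen–Fang–Zong [CCFZ]; see also [XY].
* For compact threefolds, the best result is due to Chang–Guo–You–Zhang [CGYZ], who proved the gap for the four hypersurfaces.

To my knowledge, both theorems are new for the other nine threefolds. I do not prove the conjectured bound on the degree of $\mathcal F_g$ in $q$.

### Method

Fu–Liu–Zhang–Zhou [FLZZ] study the genus two free energy of the $A_n$ singularity by writing it in terms of the critical points of a superpotential. They evaluate by residues, and they prove identities by checking poles at collisions and behaviour at infinity.

We use this idea twice. In §3 it evaluates an $A_N$ free energy in all genera. In §7 the conifold appears as a collision of $N$ critical points inside a theory that has no pole there. The principal part of $\mathcal F_g$ is then minus that $A_N$ free energy.

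The pole-free theory is the ordinary equivariant Gromov–Witten theory of a smooth variety (§4). It replaces mixed-spin-P fields and exists in any codimension.

Adding $N$ coordinates with roots of unity as weights is an idea from [CGL]. Placing a singular variety in a family with smooth total space is in the spirit of [Gu]. Transferring the pole from isolated fixed points is also the strategy of [CGYZ].

## 2. Graph sums

Let $V$ be a vector space with a pairing $\eta$. An element $f(z)\in V[[z]]$ is always inserted in a correlator as $f(-\psi)$. Put $\langle f,f'\rangle=\eta(f(-z),f'(z))$.

Let $\Omega=(\Omega_{g,n})$ be a system of ancestor correlators. Take a symmetric bivector $E(z,z')$ and a vector $T\in z^2V[[z]]$. Write $\Omega^{E,T}$ for the sum over stable graphs with vertices $\Omega$, edges $E$, and any number of extra leaves $T$. On partition functions this operation is $Z(f)\mapsto e^{\hbar\partial_E/2}Z(f+T)$, so
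$$(\Omega^{E,T})^{E',T'}=\Omega^{E+E',\,T+T'}.\tag{2}$$
We also allow leaves $uzf(z)$, where $u$ is a formal parameter.

A *splitting* is a basis $m_a$ of $V[[z]]$ whose Gram matrix is independent of $z$. Its Casimir element $C=\sum m_a(z)\otimes m^a(z')$ equals $\eta^{-1}$ when $z'=-z$. It therefore defines an edge
$$E_C=\frac{C-\eta^{-1}}{z+z'}.$$

Let $V=\mathbb C^N$ have an orthonormal basis, and let $y\in V[[z]]$ have all $y_i(0)\ne0$. The *point theory* of $y$ has the constant class $y_i(0)^{2-2g-n}$ at a vertex of colour $i$, and leaves $T=z(y-y(0))$. Write $\Phi_g(E,y)$ for its graph sum of type $(g,0)$. By the dilaton equation, adding a leaf $uzf$ replaces $y$ by $y+uf$.

By dimension, a graph sum of type $(h,n)$ sees its insertions, $C$, and $T/z$ only up to degree $3h-3+n$ in the variables $z$. This holds for any number of leaves, and it justifies the truncations below.

## 3. A free energy of the $A_N$ singularity

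For a Morse critical point $c$ of a function $W$, let
$$\mathsf G_c(f\,ds)=f(c)\,W''(c)^{-1/2}+O(z)$$
be the formal Gaussian expansion of $(-2\pi z)^{-1/2}\int e^{(W-W(c))/z}f\,ds$. It is independent of the coordinate and vanishes on the image of $zd+dW$. Let $\mathsf G$ be the vector of these expansions over the critical points. The signs of the square roots cancel in graph sums.

Let $W$ be a polynomial with simple critical points $s_1,\dots,s_N$. We use two known results.

**(a)** The vectors $\mathsf G(s^ads)$, $0\le a<N$, form a splitting whose Gram matrix is the residue pairing. Call its edge $E_W$. Up to universal constants, the coefficients of $E_W$ are the even Taylor coefficients, in Morse coordinates, of the regular part of $ds\,ds'/(s-s')^2$ [DNOPS].

**(b)** For $y=\mathsf G(ds)$, the graph sums with insertions $z^k\mathsf G(s^ads)$ are the ancestor correlators of the $A_N$ singularity. They extend holomorphically across the diagonals $s_i=s_j$ [Mi].

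**Proposition 1.** For $g\ge2$ and $W'(0)\neq0$,
$$\Phi_g\big(E_W,\mathsf G(c\,ds/s^2)\big)=-\frac{B_{2g}}{2g(2g-2)}\,\big(cW'(0)\big)^{2-2g}.$$

*Proof.* Suppose that near one critical point we multiply $W$ by $\Lambda$ and the form by $c$. A half-edge carrying $\psi^a$ scales by $\Lambda^{-a-1/2}$, and the $z^a$-coefficient of $y$ scales by $c\Lambda^{-a-1/2}$. By dimension, a vertex of type $(h,n)$ scales by
$$(c\Lambda)^{2-2h-n}.\tag{3}$$
So we may take $c=1$ and $W'=\prod(1-s/s_i)$. Call the resulting function $G_N(s_1,\dots,s_N)$. It is rational and symmetric. By (3) it is homogeneous of degree $0$.

*There are no poles on the diagonals.* Take $y=\mathsf G(\sum_k z^kv_k(s)\,ds)$, where the $v_k$ are polynomials of degree less than $N$. For large $m$, the expression $\prod_iv_0(s_i)^m\cdot\Phi_g(E_W,y)$ is a polynomial in the coefficients of the $v_k$. Expanding it at $y=\mathsf G(ds)$ and using (b), we see that its coefficients are regular on the diagonals.

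Repeated division by $W'$ reduces $ds/s^2$ to this form, with coefficients that are Laurent polynomials in the $s_i$ and with $v_0(s_i)=s_i^{-2}$. Hence $G_N$ is a Laurent polynomial.

*Behaviour at infinity.* Let $N\ge2$ and $s_N\to\infty$. The data at the other critical points converge to those for $N-1$. In the coordinate $s/s_N$ near the last critical point, $W$ has size $s_N^N$ and the form has size $s_N^{-1}$. The kernel in (a) stays bounded. By (3), every graph with a vertex of colour $N$ tends to zero. Thus $G_N\to G_{N-1}$.

It follows that no variable occurs in $G_N$ with a positive exponent. Since the total degree is $0$, the function $G_N$ is constant, and it equals $G_1$.

*The case $N=1$.* For $W'=s-1$ we have $E_W=0$ and $y=\sum(2k+1)!!\,(-z)^k$. Define numbers $r_a$ by $e^{-\sum r_ax^a}=\sum(-1)^k(2k+1)!!\,x^k$. Then, in terms of kappa classes,
$$G_1=(-1)^{g-1}\int_{\overline{\mathcal M}_g}e^{\sum r_a\kappa_a}.$$
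This integral of the Kazarian–Norbury class equals $(-1)^gB_{2g}/(2g(2g-2))$ [YZ]. Equivalently, $G_1$ is the free energy of the Bessel curve computed in [IKT]. ∎

## 4. A smooth master space

Fix $g\ge2$ and an odd integer $N>3g+3$. Put $M=N-3$. Let $f_1,\dots,f_r$ be the equations of $X$, and define
$$\mathcal X=\Big\{f_i(x)=\sum_{\alpha=1}^Na_{i\alpha}b_\alpha^{d_i},\ \ 1\le i\le r\Big\}\subset\mathbb P(w,1^N)_{[x:b]}\times\mathbb C^{rN}_a .$$

This is a smooth variety. Where $b\ne0$, there is no isotropy and the derivative of the equations in $a$ is surjective. Where $b=0$, we have $x\in X$ and the derivative in $x$ is surjective.

The torus $\mathbb T=(\mathbb C^*)^N$ acts on $\mathcal X$. The coordinates $x_j,b_\alpha,a_{i\alpha}$ have equivariant classes $w_jp$, $p-\lambda_\alpha$, $d_i\lambda_\alpha$, where $p$ is the hyperplane class. Non-equivariantly, $c_1(\mathcal X)=Np$.

The fixed locus consists of $X$ and $N$ points $P_\alpha$. We have $p|_X=H$ and $p|_{P_\alpha}=\lambda_\alpha$. The tangent weights at $P_\alpha$ are
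$$w_j\lambda_\alpha,\qquad \lambda_\alpha-\lambda_\beta,\qquad d_i\lambda_\beta\qquad(\beta\ne\alpha).\tag{4}$$
The complete invariant curves not contained in $X$ are the lines joining $P_\alpha$ to $P_\beta$ or to a point of $X$.

**Lemma 2.** Every equivariant ancestor correlator of $\mathcal X$ with insertions $p^k\psi^j$ is a polynomial in the Novikov variable $q$.

*Proof.* The space $\overline{\mathcal M}_{h,n}(\mathcal X,d)$ is proper over $\mathbb C^{rN}$. Cap the insertions with the virtual class and push forward. The result is an equivariant cycle on $\mathbb C^{rN}$ of dimension $Nd+\text{const}$. It vanishes once this dimension exceeds $rN$. ∎

Specialise $\lambda_\alpha=\zeta^\alpha$, where $\zeta=e^{2\pi i/N}$. Since $N$ is odd, no three of the points $0,\lambda_1,\dots,\lambda_N$ are collinear. Hence no weight in a localisation denominator vanishes.

Multiply the invariants of genus $h$ and degree $d$ by $(-1)^d(-\prod_{i,\alpha}d_i\lambda_\alpha)^{1-h}$, and call the resulting ancestor theory $\Omega^{\mathcal X}$. Its even state space has basis $1,p,\dots,p^{N+3}$. The pairing is the Poincaré pairing on $X$ and is $-\kappa/(N\lambda_\alpha^{N+3})$ at $P_\alpha$.

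Define
$$\mathbb S(z)\phi=\phi+\sum_ae^a\Big\langle\phi,\frac{e_a}{z-\psi}\Big\rangle_{0,2}.$$
This operator is an isometry for $\langle\ ,\ \rangle$. It carries the quantum connection $D=z\theta+p\star$ to $z\theta+p$. Since $N\ge2$, the equivariant genus zero mirror theorem gives
$$J:=\mathbb S1=\sum_{d\ge0}q^d\,\frac{c_d(p,z)}{\prod_{m=1}^d\big(1-(p+mz)^N\big)}.\tag{5}$$
When each $w_j$ divides each $d_i$, this is [Gi1, CCIT]. In general it is the equivariant form of genus zero quasimap wall-crossing [Zh], which needs no convexity.

Expand $(z\theta+p)^kJ$ at $z=\infty$. For $k<N$ its polynomial part is $p^k$. For $N\le k\le N+3$ it is $p^k$ plus a $\mathbb C[q,z]$-combination of $1,\dots,p^3$. Hence
$$1,\ D1,\ \dots,\ D^{N+3}1\ \text{ is a }\mathbb C[q,z]\text{-basis of the span of }1,p,\dots,p^{N+3}.\tag{6}$$

### Localisation

Consider the theory of the fixed locus, twisted by the inverse Euler class of its normal bundle. Let $\mathbb S_\tau$ be the analogue of $\mathbb S$ for this theory at a primary point $\tau$. From now on, expand each $q$-coefficient of $\mathbb S$ at $z=0$.

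**Lemma 3.** There is $\tau=O(q)$ such that $\Pi^\circ=\mathbb S_\tau^{-1}\mathbb S$ is a power series in $z$. Moreover, $\Omega^{\mathcal X}$ is the graph sum with:

* vertices: the twisted ancestor correlators at $\tau$;
* legs: $\Pi^\circ$ applied to the insertions;
* leaves: $z(\Pi^\circ1-1)$;
* edges: the edge of the splitting $\Pi^\circ e_a$.

*Proof.* This is Givental's argument [Gi2]; compare [CGT, CGL]. Apply virtual localisation [GP]. Call a vertex of a localisation graph *essential* if it is not contracted by stabilisation to $\overline{\mathcal M}_{h,n}$.

Removing the essential vertices leaves genus zero trees of three kinds. Tails have one node, legs have one node and one marking, and bridges have two nodes. Summing over each kind gives descendant insertions $\mathbf t(z)$, $\ell(z)\phi$ and $E^\circ(z,z')$ at the essential vertices. The sum $\ell$ includes the trivial leg.

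Choose $\tau$ so that $T^\circ=[\mathbb S_\tau^{-1}(\mathbf t-\tau)]_+$ vanishes at $z=0$. The ancestor–descendant relation replaces each descendant insertion $f$ by the ancestor insertion $[\mathbb S_\tau^{-1}f]_+$. Since $T^\circ$ is divisible by $z$, forgetting the leaves does not affect the other $\psi$-classes.

It remains to identify the legs, leaves and edges. Let double brackets denote twisted genus zero correlators with background $\mathbf t$. The standard genus zero identities [Gi3] are
$$f+\sum e^a\Big\langle\!\!\Big\langle f,\frac{e_a}{z-\psi}\Big\rangle\!\!\Big\rangle=\mathbb S_\tau[\mathbb S_\tau^{-1}f]_+,\qquad z+\mathbf t+\sum e^a\Big\langle\!\!\Big\langle\frac{e_a}{z-\psi}\Big\rangle\!\!\Big\rangle=\mathbb S_\tau(z+T^\circ).$$

Localise $\mathbb S\phi$ and $zJ$. The marking carrying $1/(z-\psi)$ lies either on a cover of a line or on a vertex. This gives exactly the two left sides, with $f=\ell\phi$. Therefore
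$$[\mathbb S_\tau^{-1}\ell\phi]_+=\Pi^\circ\phi,\qquad z+T^\circ=z\,\Pi^\circ1 .$$

Finally, localise the two-point function $\sum\mathbb S(z)e_a\otimes\mathbb S(z')e^a/(z+z')$. The unstable term and the graphs with both markings on one vertex give the same expression for $\mathbb S_\tau$. The remaining graphs give $E^\circ$, with $f\mapsto\mathbb S_\tau[\mathbb S_\tau^{-1}f]_+$ applied in both variables. Applying $\mathbb S_\tau^{-1}\otimes\mathbb S_\tau^{-1}$ gives the stated edge. ∎

## 5. The two kinds of vertices

### The threefold

Since $\prod_\alpha(x-\lambda_\alpha)=x^N-1$, the normalised twisting class on $X$ is $1$ plus classes of degree at least $N$. These classes are pulled back from $\overline{\mathcal M}_{h,0}(X,d)$, which has virtual dimension zero. In the unstable cases they are pulled back from a space of dimension at most $4$. So the twisted theory is the ordinary Gromov–Witten theory of $X$.

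Cyclic permutation of the indices $\alpha$ fixes $X$ and multiplies the weights by $\zeta$. Also, $q$ has degree $N$. Hence every quantity attached to $X$ alone is homogeneous modulo $N$, with $\deg H=\deg z=1$.

In particular, $\tau|_X$ is a multiple of $H$. On the odd cohomology of $X$, the operator $\Pi^\circ$ is a series in $z^N$. So odd classes do not occur in edges in our range of degrees. **From now on we use only even classes and work modulo $z^M$.**

By (5), $J|_X$ equals $I$ up to terms of degree at least $N$. The degree zero part of $\Pi^\circ1|_X$ is thus $\mathbb S_\tau^{-1}I$. It is a power series in $z$, so it is a scalar. This forces the scalar to be $I_0$ and $\tau|_X=HI_1/I_0$.

Put $\varphi_k=I_0(\theta t\cdot H\star)^k1$ for $0\le k\le3$. Then $\langle\varphi_k,\varphi_{3-k}\rangle=\kappa/\delta$, and the other pairings vanish. So $\varphi_k=\gamma_kH^k$, where
$$\gamma_0=I_0,\qquad\gamma_1=I_0\,\theta t,\qquad\gamma_2=(\delta\gamma_1)^{-1},\qquad\gamma_3=(\delta\gamma_0)^{-1}.$$
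Write $D$ also for the quantum connection of $X$, and put $\varphi_4=0$. We obtain
$$\Pi^\circ(D^k1)|_X=D^k\varphi_0,\qquad D\varphi_k=\varphi_{k+1}+z(\theta\log\gamma_k)\,\varphi_k.\tag{7}$$
All coefficients in the basis $\varphi_k$ lie in $\mathcal R[z]$.

### The points

Put
$$\Gamma^\natural(x)=\exp\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\Big(\frac zx\Big)^{2k-1},\qquad \gamma(x)=x^{1/2}e^{(x\log x-x)/z}\,\Gamma^\natural(x).$$
Stirling's series gives $\gamma(x+z)=(x+z)\gamma(x)$.

By Mumford's formula, removing the Hodge classes at $P_\alpha$ amounts to dividing the $\alpha$-component of $\Pi^\circ$ by $\prod_w\Gamma^\natural(w)$, where $w$ runs over the weights (4) [Gi2]. Call the resulting isometry $\Pi$. Use an orthonormal basis of the span $V_{pt}$ of the points.

Define a superpotential and an amplitude by
$$W(p)=lp-\int_0^p\log(1-x^N)\,dx,\qquad \mathcal A=\mathcal A_0\mathcal A_1,$$
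$$\mathcal A_0=\frac{\prod_i\Gamma^\natural(d_ip)}{\prod_j\Gamma^\natural(w_jp)},\qquad \mathcal A_1=\frac{(1-p^N)^{-1/2}}{\prod_\beta\Gamma^\natural(p-\lambda_\beta)\prod_{i,\beta}\Gamma^\natural(d_i\lambda_\beta)} .$$
The critical points of $W$ are $L_\alpha=\zeta^\alpha L$, where $L=\delta^{1/N}$.

**Lemma 4.** The point component of $\Pi(D^k1)$ is $\sqrt{-\kappa}\;\mathsf G(p^{k-2}\mathcal A\,dp)$. Its $z$-coefficients are Laurent polynomials in $L_\alpha$, the same polynomials for every $\alpha$.

*Proof.* Let $h(y,z)$ be $e^{O(y^2)/z}$ times a power series. We claim that, as a formal Gaussian integral,
$$\int Q^{y/z}\,h(y,z)\,\frac{dy}{\gamma(y)}=\text{const}\cdot\sum_{d\ge0}\frac{Q^d\,h(dz,z)}{d!\,z^d}.\tag{8}$$

For $h=1$, the left side is $e^{Q/z}$ times a series in $z/Q$. The functional equation of $\gamma$ shows that it is killed by $zQ\partial_Q-Q$, so that series is constant. Applying $(zQ\partial_Q)^k$ proves (8) for $h=y^k$. The general case follows by expanding in total degree in $(y,z,Q)$, since $y^2/z$ has positive degree.

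Up to factors independent of $p$, the function $e^{W/z}p^{-2}\mathcal A$ equals
$$(-q)^{p/z}\,\frac{\prod_i\gamma(d_ip)}{\prod_j\gamma(w_jp)\prod_\beta\gamma(p-\lambda_\beta)\prod_{i,\beta}\gamma(d_i\lambda_\beta)} .$$
Multiply by $p^k$ and apply (8) with $y=p-\lambda_\alpha$, absorbing the linear part of the remaining phase into $Q$. By (5), the resulting sum is proportional to
$$(z\theta+p)^kJ|_{P_\alpha}\Big/\prod_w\Gamma^\natural(w).$$

Removing the exponential factors proves the formula up to a numerical constant. At $q=z=0$ we have $\mathsf G_{L_\alpha}(p^{-2}\mathcal A\,dp)^2=1/(N\lambda_\alpha^{N+3})$. Comparison with the pairing at $P_\alpha$ shows that the constant is $\sqrt{-\kappa}$.

Since $N$ is odd, the Gaussian coefficients are rational in $L_\alpha$, with poles only at $0$ and at $N$-th roots of unity. Poles of the second kind do not occur, because $\Pi$ is regular at $q=0$ for every $\alpha$. ∎

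### Summary

Sum the parts of the leaves that are linear in $z$ by the dilaton equation. Let $y$ be the point component of $\Pi1$. Let $\Omega^{loc}$ consist of $I_0^{2-2h-n}$ times the ancestor correlators of $X$, together with the vertices of the point theory of $y$. Identify the state spaces by $\Pi$. Then
$$\Omega^{\mathcal X}=(\Omega^{loc})^{E_C,T},\qquad\text{and by (2),}\qquad \Omega^{loc}=(\Omega^{\mathcal X})^{-E_C,-T}.\tag{9}$$
Here $C$ is the Casimir element of the basis $p^k$, and $T=z(y-y(0))$.

The matrix of $\Pi$ has entries in $\mathcal R[L][z]$. So does its inverse, which is its adjoint.

## 6. Proof of Theorem A

We have $\Omega^{loc}_{g,0}=\mathcal F_g$. By Lemma 2 and (9), this lies in $\mathcal R[L]$, as do the other $X$-correlators in the basis $\varphi_k$.

Since $Sp_4$ is connected, the Picard–Vessiot field of (1) is linearly disjoint from $\mathbb C(L)$ over $\mathbb C(q)$. The substitution $L\mapsto\zeta L$ only permutes the points. Hence these correlators lie in $\mathcal R$.

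Let $\partial$ be a derivation of $\mathcal R$ over $\mathbb C[q,\delta^{-1}]$. Let it act on coefficients in the basis $p^k$. It kills $\Omega^{\mathcal X}$ and $C$. By Lemma 4 it kills the orthonormal basis of $V_{pt}$. It therefore kills $T$, and also the $X$-components $D^k\varphi_0$ of the vectors $D^k1$.

So the only quantity on the right of the second identity in (9) that varies is
$$\eta_X^{-1}=\frac\delta\kappa\sum_k\varphi_k\otimes\varphi_{3-k}.$$
Differentiating the graph sum gives
$$\partial\mathcal F_g=\frac12\Big(\Omega^{loc}_{g-1,2}+\sum_{h=1}^{g-1}\Omega^{loc}_{h,1}\otimes\Omega^{loc}_{g-h,1}\Big)\Big(\frac{\partial\eta_X^{-1}}{z+z'}\Big).\tag{10}$$

By (7), $\varphi_k=z^k\mathcal Q_k\varphi_0$, where $\theta$ acts as $D/z$ and
$$\mathcal Q_1=\theta-B,\qquad\mathcal Q_2=\mathcal Q,\qquad\mathcal Q_3=(\theta+U_1-B+\theta\log\delta)\,\mathcal Q .$$
The derivation $\partial$ acts on the coefficients of these monic operators.

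First take $\partial=\partial_B$, with $U_1,U_2,\theta U_2$ fixed. Then $\partial\varphi_1=-z\varphi_0$ and $\partial\varphi_2=0$. Constancy of the pairings gives $\partial\varphi_3=-z\varphi_2+cz^3\varphi_0$ for some $c$. The constant term of $\theta\circ\mathcal Q$ is $\theta U_2$, which is fixed, so $c=0$.

The bivector in (10) is then a multiple of $\varphi_0\otimes\varphi_2+\varphi_2\otimes\varphi_0$. It contributes zero, by the fundamental class axiom and dimension. Thus $\mathcal F_g$ is a polynomial in $U_1,U_2,\theta U_2$.

Next take $\partial=\partial_A$, with $B,\theta B,\theta^2B$ fixed. Then $\partial\varphi_1=0$ and $\partial\varphi_2=-z\varphi_1$. Constancy of the pairings gives $\partial\varphi_3=cz^3\varphi_0$. Differentiating the identity $(\mathcal Q_3I_0)/I_0=0$ gives $c=0$.

The bivector in (10) is now $-(\delta/\kappa)\,\varphi_1\otimes\varphi_1$. The divisor equation turns (10) into the stated anomaly equation. ∎

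## 7. Proof of Theorem B

Extend $\sigma$ by $\sigma(L)=L$, apply it to (7) and (9), and expand at the conifold point. We keep the same notation. Put
$$\mathcal O=\mathbb C[[l]]=\mathbb C[[\delta]],\qquad K=\mathbb C((L)),\qquad S=\mathcal O[z]/(z^M).$$
Now $A,B\in\mathcal O$ and $\mathcal Q\varpi_1=0$.

Let $\mathcal M$ be the $S$-span of $1,p,\dots,p^{N+3}$. Its pairing is perfect over $S$. By Lemma 2, **the correlators $\Omega^{\mathcal X}$ take values in $\mathcal O$ on $\mathcal M$.** We will change the splitting and the leaves inside $\mathcal M$ so that $X$ decouples from the points.

### Step 1. Residues

At $l=0$ we have $W=p^{N+1}/(N+1)+\cdots$. By versality of the $A_N$ unfolding, there is a coordinate $s=p\cdot(\text{unit})\in\mathcal O[[p]]$ in which $W$ is a polynomial of degree $N+1$ with monic derivative.

Let $\mathcal B$ be the image under $\mathsf G$ of the regular forms $\mathcal O[[p,z]]\,dp$, modulo $z^M$. By Weierstrass division, it is the free $S$-module on the splitting $\mathsf G(s^ads)$, $0\le a<N$.

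On $\mathcal P=p^{-2}\,\mathcal O[[p,z/p]]\,dp$ define
$$\rho(\omega)=z\operatorname{Res}_{p=0}e^{W/z}\omega\ \in\ \mathcal O[[z]].$$
Give $p,L,l,z$ the weights $1,1,N,N+1$. Both $\rho$ and $\mathsf G$ respect the weight filtration up to a fixed shift. They may therefore be computed term by term on $\mathcal P$.

**Lemma 5.**

1. If $\omega\in\mathcal P$ and $\rho(\omega)=O(z^N)$, then $\mathsf G(\omega)\in\mathcal B$.
2. $\rho(p^{k-2}\mathcal A\,dp)=(z\theta)^k\varpi_1+O(z^N)$ for all $k\ge0$.

*Proof.* (1) Both maps kill the image of $zd+dW$. For $j\ge1$ and $k\le-2$ we may thus replace
$$z^jp^k\,dp\quad\text{by}\quad-\frac{z^{j-1}p^{k+1}W'}{k+1}\,dp .$$
This stays in $\mathcal P$, lowers $j$, and does not lower the weight. So $\omega$ reduces to
$$a\,\frac{dp}{p^2}+b\,\frac{dp}p+(\text{regular}),\qquad a\in\mathcal O,\quad b\in\mathcal O[[z]].$$
Its residue $\rho$ is $al+zb$. The hypothesis gives $a=0$ and $b\equiv0\pmod{z^M}$.

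(2) The series $\mathcal A_1$ and $e^{(W-lp)/z}$ are invariant under $(p,z)\mapsto(\zeta p,\zeta z)$. They equal $1$ up to terms of degree at least $N$ in $(p,z)$, and such terms contribute $O(z^N)$. Put $x=p/z$. It remains to show that
$$\operatorname{Res}_x\,e^{lx}x^{-2}\mathcal A_0\,dx=\varpi_1 .$$

Write $\varpi_1=\sum\beta_kl^k/k!$. The function $\varpi_1\log l$ solves (1) modulo holomorphic germs. Hence its formal Laplace transform $\hat\varpi(x)=\sum\beta_kx^{-k-1}$ satisfies
$$x^4\,\hat\varpi(x)=\prod_k(x-1+\nu_k)\;\hat\varpi(x-1).$$
By the functional equation of $\gamma$, so does $x^{-2}\mathcal A_0$. The ratio of the two solutions is a periodic Laurent series in $1/x$, hence a constant. Both solutions begin with $x^{-2}$, so they are equal. ∎

### Step 2. A new splitting of $\mathcal M$

Let $\Lambda$ be the span of $\varphi_2$ and $\varphi_3$ over $K[z]/(z^M)$. It is isotropic and stable under $D$. By (6), the module $\mathcal M$ has the basis
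$$f_0=1,\qquad f_1=(D-zB)1,\qquad m_k=D^k\big(D-z(A+B)\big)f_1\quad(0\le k\le N+1).$$

By (7), the $X$-components of $f_0$ and $f_1$ are $\varphi_0$ and $\varphi_1$. The $X$-components of the $m_k$ lie in $\Lambda$. Since $\mathcal Q\varpi_1=0$, Lemmas 4 and 5 show that the point components of the $m_k$ lie in $\mathcal B$.

Put $\varphi^0=(\delta/\kappa)\varphi_3$ and $\varphi^1=(\delta/\kappa)\varphi_2$. Each $\varphi^i$ pairs to $1$ with $f_i$ and to $0$ with the other basis vectors. Since the pairing on $\mathcal M$ is perfect, $\varphi^0,\varphi^1\in\mathcal M$. Define
$$f_i'=f_i-\tfrac12\sum_j\langle f_j,f_i\rangle\,\varphi^j .$$
Then $f_0',f_1',\varphi^0,\varphi^1$ have the standard hyperbolic Gram matrix.

Let $\mathcal N\subset\mathcal M$ be their orthogonal complement. It is free of rank $N$, its pairing is perfect, and it lies in the span of the $m_k$.

Since $\Lambda$ is isotropic, taking point components is an isometry $\mathcal N\to\mathcal B$. Both modules are free of rank $N$ with perfect pairings, so the determinant of this map is a unit. Thus
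$$\mathcal N\xrightarrow{\ \sim\ }\mathcal B.\tag{11}$$

Lift the basis $\mathsf G(s^ads)$ to $\mathcal N$. Together with $f_0',f_1',\varphi^0,\varphi^1$, this gives a splitting of $\mathcal M$. Let $C'$ be its Casimir element. Both $C$ and $C'$ come from splittings of $\mathcal M$, so
$$E_{C'}-E_C\in\mathcal M\otimes\mathcal M.\tag{12}$$

On the other hand, $\eta_X^{-1}=\sum_{i=0,1}(\varphi_i\otimes\varphi^i+\varphi^i\otimes\varphi_i)$, and the $X$-component of $f_i'-\varphi_i$ lies in $\Lambda$. Therefore
$$E_{C'}\in E_W+\Lambda\otimes\Lambda+\Lambda\otimes V_{pt}[z']+V_{pt}[z]\otimes\Lambda.\tag{13}$$

### Step 3. New leaves

The derivative $\frac{dW}{ds}(0)$ is $l$ times a unit. Hence
$$c=\varpi_1\Big/\frac{dW}{ds}(0)$$
is a unit of $\mathcal O$, and $\rho(c\,ds/s^2)=\varpi_1$. By Lemma 5 and (11), there is $n\in\mathcal N$ whose point component $n_{pt}$ satisfies
$$y+n_{pt}=\sqrt{-\kappa}\;\mathsf G(c\,ds/s^2).\tag{14}$$
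The $X$-component of $n$ lies in $\Lambda$.

### Step 4. Comparing principal parts

By (2) and (9),
$$(\Omega^{\mathcal X})^{E_{C'}-E_C,\ uzn}_{g,0}=(\Omega^{loc})^{E_{C'},\ T+uzn}_{g,0}.$$
By (12), the left side lies in $\mathcal O[[u]]$.

On the right side, (13) shows that every insertion at an $X$-vertex lies in $\Lambda$. A vertex with $k\ge1$ such insertions vanishes, because the insertions have total degree at least $2k$ while the virtual dimension is $k$.

So the only surviving graph containing an $X$-vertex is the single vertex of genus $g$ with no half-edges. All other graphs have only point vertices and edges $E_W$. We conclude that
$$\sigma(\mathcal F_g)+\Phi_g(E_W,\,y+u\,n_{pt})\in\mathcal O[[u]].$$

At $z=0$, the vector $n_{pt}$ comes from a regular form, while $y$ comes from a form with a double pole at $p=0$. Hence
$$\epsilon_\alpha:=n_{pt,\alpha}(0)/y_\alpha(0)=O(L^2).$$
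The function $\Phi_g(E_W,y+un_{pt})$ is a polynomial over $K$ in $u$ and the quantities $(1+u\epsilon_\alpha)^{-1}$. Its series in $u$ therefore converges $L$-adically at $u=1$.

Since $\mathcal O$ is closed in $K$, we may set $u=1$. Then (14) and Proposition 1 give
$$\sigma(\mathcal F_g)-\frac{B_{2g}}{2g(2g-2)}\,\big(-\kappa\,\varpi_1^2\big)^{1-g}\in\mathcal O .$$
The left side is a meromorphic germ, so it is holomorphic. Multiplying by the unit $\varpi_0^{2g-2}$ proves Theorem B. ∎
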